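\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\KK}{\mathbb K}
\newcommand{\kk}{\Bbbk}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Triple covers of canonical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Surfaces of general type, canonical map, triple covers, Prym varieties, Manin map.}

\begin{abstract}
We prove that if the canonical image of a surface of general type is a canonical surface, and if the geometric genus is large, then the canonical map has degree at most $2$. This lowers Beauville's bound $3$ to its optimal value and answers a question of Mendes Lopes and Pardini. The proof rests on a study of the families of \'etale triple covers of plane quartics whose Prym variety is constant.
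\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a minimal complex surface of general type whose canonical map is generically finite, of degree $d$, onto a surface $\Sigma$. Beauville \cite{Be} showed that there are two possibilities. Either $p_g(\Sigma)=0$, which is called case (A), or $p_g(\Sigma)=p_g(S)$, which is called case (B). In the second case $\Sigma$ is a \emph{canonical surface}, that is, the image of a surface of general type under a birational canonical map.

\medskip

When $p_g(S)$ is large, the Bogomolov--Miyaoka--Yau inequality gives $d\le 9$ in case (A) and $d\le3$ in case (B) \cite{Be}. Xiao \cite{X1} improved the first bound to $d\le 8$, which is attained for arbitrarily large $p_g$. The parallel problem for canonical maps composed with a pencil is treated in \cite{Ch,BCG}.

\medskip

In case (B), sequences with $d=2$ and unbounded $p_g$ were constructed by Beauville and by Ciliberto, Pardini and Tovena \cite{CPT}. For $d\ge 3$ only sporadic examples are known. In their survey, Mendes Lopes and Pardini ask whether the invariants are unbounded for $d=3$ \cite[Question 5.4]{MP}. More recently, Mendes Lopes, Pardini and Pignatelli \cite{MPP} obtained boundedness results for canonical maps of odd degree when the general canonical curve is smooth, and Borisov, Rito and Roulleau \cite{BRR} excluded the extreme value $d=9$ in case (B). Our aim is to answer the question, with no assumption on the canonical curves.

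\begin{theorem}\label{t.main}
There is an integer $n_0$ such that every surface in case (B) with $p_g\ge n_0$ has canonical map of degree at most $2$.
\end{theorem}

Given Beauville's bound, this is the case $c=0$ of the following statement.

\begin{theorem}\label{t.cover}
For every integer $c\ge0$ there is an integer $n(c)$ with the following property. Let $Y$ be a surface of general type with birational canonical map and $p_g(Y)\ge n(c)$. If $S\dashrightarrow Y$ is a rational map of degree $3$, then $p_g(S)>p_g(Y)+c$.
\end{theorem}

The proof gives no explicit value for $n_0$ or $n(c)$.

\medskip

Here is the plan. Section 2 collects the numerical consequences of the inequality $p_g(S)\le p_g(Y)+c$, and introduces a moduli space $\cR$ of \'etale triple covers of non-hyperelliptic curves of genus $3$. In Section 3 we show that a counterexample with large $p_g$ carries a pencil of such covers. Its base is a curve of bounded genus, whose image under the Prym map has bounded degree. The existence of the pencil is a case of a conjecture of Reid \cite{Re2} on surfaces of small slope, and we prove what we need of it directly.

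\medskip

Section 4 is about the fibers of the Prym map on $\cR$. For cyclic covers they have positive dimension (see Faber \cite{Fa} and Albano--Pirola \cite{AP}). We split the holomorphic $1$-forms into eigenspaces for the deck group, and obtain the following result from the relations between their wedge products.

\begin{theorem}\label{t.prym}
Let $Z\subset\cR$ be an irreducible subvariety of positive dimension which is contracted by the Prym map. Then the Albanese map of a smooth projective model of $Z$ is not surjective.
\end{theorem}

In Section 5 we pass to the limit along a sequence of counterexamples. The limit is a subvariety of a Prym fiber. Using Manin's homomorphism \cite{Ma} and a theorem of Buium \cite{Bu}, we show that its Albanese map is surjective, which contradicts Theorem \ref{t.prym}. The last section contains two examples.

\section{Preliminaries}

\subsection{Numerical invariants}\label{ss.num}

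Fix $c\ge 0$. Let $\pi:S\dashrightarrow Y$ be a map of degree $3$ between minimal surfaces of general type. Assume that the canonical map of $Y$ is birational onto its image $\Sigma$, and that
$$p_g(S)\le n+c,\qquad n:=p_g(Y).$$
A quantity is \emph{bounded}, or $O(1)$, if it is bounded in terms of $c$ alone.

Choose a birational morphism $\rho:S'\to S$, with $S'$ smooth, such that $\pi$ induces a morphism $\pi':S'\to Y$. Write $L=\rho^*K_S$ and
$$K_{S'}=\pi'^*K_Y+R=L+E,$$
where $R$ is the ramification divisor and $E$ is exceptional. For large $m$, the system $|mK_Y|$ is free and $mE$ is the fixed part of $|mK_{S'}|$. Hence $R':=R-E$ is effective. As $L=\pi'^*K_Y+R'$ is nef,
$$K_S^2\ \ge\ L\cdot\pi'^*K_Y\ =\ 3K_Y^2+R'\cdot\pi'^*K_Y.$$
We combine this with Castelnuovo's inequality $\deg\Sigma\ge3n-7$ (see \cite[\S2.2]{MP}) and with $K_S^2\le9\chi(\mathcal O_S)$. The result is
\begin{equation}\label{e.num}
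3n-7\le\deg\Sigma\le K_Y^2\le 3n+3c+3,\qquad q(Y)\le q(S)\le c+3,
\end{equation}
\begin{equation}\label{e.ram}
R'\cdot\pi'^*K_Y\le 9c+30.
\end{equation}
In particular, $h^0(2K_Y)=K_Y^2+\chi(\mathcal O_Y)\le 4n+3c+4$.

\subsection{\'Etale triple covers and their Prym varieties}

Let $C\to G$ be a connected \'etale cover of degree $3$, not necessarily Galois, of a non-hyperelliptic curve of genus $3$. Then $C$ has genus $7$, and it is not hyperelliptic. The \emph{Prym variety} $P$ is the identity component of the kernel of the norm $JC\to JG$. It is an abelian fourfold, and the polarization induced on it has finitely many possible types.

\begin{lemma}\label{l.rigid}
An automorphism of the diagram $C\to G$ which acts trivially on $P[5]$ is the identity.
\end{lemma}

\begin{proof}
Such an automorphism $\tau$ has finite order, so it acts trivially on $P$ by Serre's lemma. Hence $C/\langle\tau\rangle$ has genus at least $4$. If $\tau\ne1$, the Riemann--Hurwitz formula forces $\tau$ to be an involution whose quotient has genus exactly $4$. Then $\tau$ acts by $-1$ on $H^0(K_G)$, and $G$ is hyperelliptic.
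\end{proof}

Therefore the covers $C\to G$ equipped with a basis of $P[5]$ have a fine moduli space $\cR$. It is quasi-projective, and it is finite and \'etale over the moduli stack of non-hyperelliptic curves of genus $3$. The \emph{Prym map} $\cR\to\cA$ takes values in a finite union $\cA$ of fine moduli spaces of polarized abelian fourfolds with a basis of the $5$-torsion. All these objects are defined over $\mathbf Q$. Along any curve in $\cR$, the isomorphism classes of $G$ and of $C$ both vary.

\section{The pencil of curves of genus $3$}

We keep the notation of \S\ref{ss.num}, and we assume throughout this section that $n$ is large in terms of $c$.

\subsection{Projections of a general linear section}

Put $r=n-2$ and $c'=3c+9$. Let $\Gamma\subset\PP^{r-1}$ be a general section of $\Sigma$ by a linear space of codimension $2$. It has at least $3r-1$ points. They are in linearly general position, and monodromy acts on them through the full symmetric group. Any $2r-1$ of them impose independent conditions on quadrics (see \cite[Chapter 3]{Ha} for these facts). The number of conditions imposed on quadrics by all of $\Gamma$ is at most
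$$h^0(2K_Y)-n-(n-1)\le 2r+c'.$$

Let $k$ be one of the two integers $3c'+9$ and $3c'+10$. The next proof uses projections from two disjoint subsets of $\Gamma$. This is the operation known as shortening in the study of products of codes \cite{MZ}.

\begin{lemma}\label{l.points}
Let $I\subset\Gamma$ have $r-k$ elements. The projection of $\Gamma\setminus I$ from $I$ lies on an irreducible curve of degree at most $k+c'$ in $\PP^{k-1}$.
\end{lemma}

\begin{proof}
Choose $J\subset\Gamma\setminus I$ with $r-k$ elements, and let $\Gamma'=\Gamma\setminus(I\cup J)$, so that $|\Gamma'|\ge r$. Let $U$ and $U'$ be the $k$-dimensional spaces of linear forms vanishing on $I$ and on $J$. The products $UU'$ vanish on $I\cup J$, so their restrictions to $\Gamma'$ span a space of dimension at most
$$2r+c'-2(r-k)=2k+c'.$$

The two projections embed $\Gamma'$ in the Segre variety $\PP^{k-1}\times\PP^{k-1}$. The intersection of this variety with the linear span of $\Gamma'$ has a bounded number of irreducible components. The subsets which they cut on $\Gamma'$ are permuted by the symmetric group of $\Gamma'$. A proper non-empty subset has at least $|\Gamma'|$ translates, so one component $X$ contains all of $\Gamma'$. The spaces $U$ and $U'$ restrict injectively to $X$, and $\dim(UU')|_X\le2k+c'$.

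Let $X'\subset X$ be an irreducible curve to which $U$ and $U'$ restrict injectively. Let $s$ be the degree of its image under the first projection. We claim that $s\le k+c'$.

Take general points $p_1,\dots,p_{k-1}$ of $X'$, and a nonzero $u\in U$ vanishing at them. The hyperplane $u=0$ meets the image of $X'$ in $s$ points in general position. Choose points $q_1,\dots,q_j$ of $X'$ above $j=\min(s-k+1,k-2)$ of the remaining ones. For each $i$, some element of $U$ vanishes at all the $q_l$ but not at $p_i$, and some element of $U'$ vanishes at the other $p_l$ but not at $p_i$. Moreover $U$ separates each $q_l$ from the other ones. So $UU'$ imposes independent conditions on these $\min(s,2k-3)$ points. Since $uU'$ vanishes at all of them,
$$2k+c'\ge k+\min(s,2k-3).$$
As $2k-3>k+c'$, the claim follows.

If the first projection of $X$ had dimension at least $2$, general complete intersection curves of high degree in $X$ would violate the claim. So this projection is a curve, of degree at most $k+c'$. Exchanging one point of $J$ with a point of $\Gamma'$ gives a second such curve, which has more than $(k+c')^2$ points in common with the first. The two curves coincide, so the curve contains the image of $J$ as well.
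\end{proof}

\subsection{Construction of the pencil}

Let now $I$ be a set of $r-k$ general points of $\Sigma$. Let $\Sigma_I\subset\PP^{k+1}$ be the image of $\Sigma$ under the projection from $I$. Its general section of codimension $2$ is the projection of $\Gamma\setminus I$. Hence $\Sigma_I$ is birational to $\Sigma$ and has degree at least $2r$.

The following lemma is a case of the lifting theorem of Chiantini and Ciliberto \cite{CC}. We recall their argument.

\begin{lemma}
The surface $\Sigma_I$ lies on an irreducible threefold of degree at most $k+c'$.
\end{lemma}

\begin{proof}
For a general linear space $\Lambda$ of codimension $2$, Lemma \ref{l.points} gives a curve $X_\Lambda\subset\Lambda$ through $\Sigma_I\cap\Lambda$. It is unique, so these curves form an algebraic family. Let $\mathcal N$ be the normal sheaf, modulo torsion, of the map from the normalization of $X_\Lambda$ to $\PP^{k+1}$. It is globally generated and has bounded degree. So a nonzero section of $\bigwedge^3\mathcal N$ has a bounded number of zeros.

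Each first order deformation of $\Lambda$ gives a section of $\mathcal N$. At a point of $\Sigma_I\cap\Lambda$, its value lies in the image of the tangent plane of $\Sigma_I$. The wedge product of three such sections therefore has at least $2r$ zeros, and it vanishes identically. It follows that the curves $X_\Lambda$ sweep out a threefold. By Bertini's theorem, its section by a general $\Lambda$ is $X_\Lambda$.
\end{proof}

\begin{proposition}\label{p.pencil}
There is a fibration $f:Y\to B$ whose general fiber $G$ is a non-hyperelliptic curve of genus $3$. Moreover $K_Y-aG$ is numerically equivalent to an effective divisor, where $a=\lfloor(n-1)/3\rfloor$.
\end{proposition}

\begin{proof}
We use two classical results.
\begin{itemize}
\item For $k\ge10$, a nondegenerate surface of degree less than $\frac43(k-2)$ in $\PP^k$ is covered by lines \cite{Re1,X1}.
\item A threefold covered by a family of lines of dimension at least $3$ is $\PP^3$, a quadric, or is covered by a one-parameter family of planes (B. Segre; see \cite{Ro}).
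\end{itemize}
Since $k+c'<\frac43(k-2)$, the general hyperplane section of the threefold above is covered by lines. So infinitely many lines of the threefold pass through its general point, and it is covered by planes. Hence $\Sigma_I$ is covered by a one-parameter family of irreducible plane curves.

Only one curve from such families passes through a general point of $\Sigma_I$. Suppose otherwise. Then there are two families, possibly equal, such that a general member $F$ of the first meets a general member $F'$ of the second at a general point of $F'$. Fix three general members $F_1,F_2,F_3$ of the first family. The span of a general $F'$ is generated by three points lying on $F_1,F_2,F_3$. Thus $\Sigma_I$ lies in a $\PP^8$, which is absurd.

We have obtained a pencil $\mathcal F_I$ on $\Sigma$. Take $k=3c'+9$ and $p\in I$. The same construction for $k+1$ gives a pencil $\mathcal F_{I\setminus\{p\}}$, whose members project to plane curves in $\Sigma_I$. By uniqueness, it is equal to $\mathcal F_I$. So the pencil does not change when one point of $I$ is moved, and it is independent of $I$.

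Let $G$ be its general member, seen on $Y$, and let $h$ be the rank of the restriction of $H^0(K_Y)$ to $G$. For general $I$, the sections vanishing on $I$ restrict to $G$ with rank $\min(h,k+2)$. Hence $h\le3$. It follows that some canonical divisor contains $a$ general members of the pencil. Then $K_Y\cdot G\le K_Y^2/a<11$, and the index theorem gives $G^2=0$. So the pencil is a fibration $f:Y\to B$, of genus $g\le6$.

The curve $G$ is not hyperelliptic, because the canonical map of $Y$ is birational. The genus of $B$ is at most $q(Y)$. By \eqref{e.num}, the slope $K_{Y/B}^2/\deg f_*\omega_{Y/B}$ is therefore $3+O(1/n)$. But the slope is at least $4-4/g$ in general \cite{X2}, and at least $24/7$ for non-hyperelliptic fibrations of genus $4$ \cite{Kn}. Hence $g=3$.
\end{proof}

\subsection{The cover along the pencil}

\begin{lemma}\label{l.etale}
For a general fiber $G$, the map $C=\pi'^{-1}(G)\to G$ is a connected \'etale cover.
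\end{lemma}

\begin{proof}
Let $\Delta\subset Y$ be an irreducible curve which dominates $B$. Write $K_Y\equiv aG+m\Delta+\Delta'$, where $\Delta'$ is effective and does not contain $\Delta$. Then $m\le K_Y\cdot G=4$. By adjunction,
$$K_Y\cdot\Delta\ge a+m\Delta^2\ge a-m(2+K_Y\cdot\Delta),$$
so $K_Y\cdot\Delta\ge(a-8)/5$. By \eqref{e.ram}, no component of $R'$ dominates $B$. A curve of $S'$ which dominates $B$ thus has positive intersection with $L=\pi'^*K_Y+R'$, so it is not a component of $E$. Hence $R$ is contained in fibers, and $C\to G$ is \'etale.

If $C$ were disconnected, the Stein factorization of $S'\to B$ would give a cover $h:B_1\to B$ of degree $3$, of genus at most $q(S)$. The bundle $f_*\omega_Y$ has rank $3$ and degree $n+O(1)$. The Riemann--Roch theorem would then give $p_g(S)\ge h^0(h^*f_*\omega_Y)\ge3n-O(1)$, a contradiction.
\end{proof}

Let $P$ be the Prym variety of the generic fiber. Let $h:B'\to B$ be the Galois cover given by the field of definition of $P[5]$. It has bounded degree, and a basis of $P[5]$ defines a rational map $\psi:B'\dashrightarrow\cR$.

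\begin{proposition}\label{p.bounded}
The genus of $B'$ is bounded. The composition of $\psi$ with the Prym map has bounded degree, for a fixed projective embedding of $\cA$.
\end{proposition}

\begin{proof}
The trace gives a splitting $(f\pi')_*\omega_{S'/B}=f_*\omega_{Y/B}\oplus\cE$, and
$$\deg\cE=\chi(\mathcal O_S)-\chi(\mathcal O_Y)-4(g(B)-1)=O(1).$$
The bundle $\cE$ is the upper canonical extension of the Hodge bundle of $P$ \cite{Ko}. Over $B'$ the local monodromies of $P$ are unipotent. The extended Hodge bundle $\cE'$ on $B'$ is a subsheaf of $h^*\cE$, and the inclusion is strict above each point of $B$ with non-unipotent monodromy. Also $\deg\cE'$ is the degree of the map from $B'$ to the Satake compactification of $\cA$, with respect to the ample Hodge class. Thus
$$0\le\deg\cE'\le\deg h\cdot\deg\cE=O(1).$$
This proves the second assertion. It also bounds the number of points of $B$ with non-unipotent monodromy.

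The points with nontrivial unipotent monodromy are sent to the Satake boundary. A curve of bounded degree which is not contained in the boundary meets it in a bounded number of points. So $h$ has a bounded number of branch points.
\end{proof}

\section{Families of triple covers with constant Prym variety}

In this section we prove Theorem \ref{t.prym}. We shrink $Z$ so that it is smooth, and we denote by $\bar Z$ a smooth projective model. Let $\cC\to\cG\to Z$ be the family of covers and $f:\cC\to Z$ the projection. The family of Prym varieties is a product $P\times Z$.

We shall use the Castelnuovo--de Franchis theorem in the following form \cite{Ca}. If two linearly independent holomorphic $1$-forms on a smooth projective variety have zero wedge product, they are pulled back by a fibration onto a curve of genus at least $2$.

\subsection{Degenerations}

Let $T$ be a smooth projective curve with a non-constant rational map to $Z$. After a base change, the family extends to an admissible cover $\cC_T\to\cG_T$ of stable curves over $T$. This cover is \'etale away from the nodes of the fibers, and $\omega_{\cC_T/T}$ is the pull-back of $\omega:=\omega_{\cG_T/T}$. Above a node $xy=t^m$ lie nodes $uv=t^{m/e}$, whose ramification indices $e$ add up to $3$.

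Let $g:\cG_T\to T$ be the projection, $\mathcal H=g_*\omega$, $\lambda=\deg\mathcal H>0$ and $\kappa=\omega^2$.

\begin{lemma}\label{l.nodes}
The cover is totally ramified at every node. Moreover $\kappa=3\lambda$, and $\Sym^2\mathcal H\to g_*\omega^2$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\delta$ and $\delta'$ be the numbers of nodes of the fibers of $\cG_T$ and $\cC_T$, counted with their exponents. Then $\delta'\ge\delta/3$, with equality exactly when all nodes are totally ramified. As $P$ is constant, the Hodge bundle of $\cC_T$ also has degree $\lambda$. Noether's formula gives
$$12\lambda=\kappa+\delta=3\kappa+\delta',$$
so that $0\le3\delta'-\delta=8(3\lambda-\kappa)$. On the other hand, $\Sym^2\mathcal H\to g_*\omega^2$ is generically an isomorphism, between bundles of degrees $4\lambda$ and $\lambda+\kappa$. Hence $\kappa\ge3\lambda$, and equality holds everywhere.
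\end{proof}

\begin{lemma}
The covers parametrized by $Z$ are cyclic.
\end{lemma}

\begin{proof}
Suppose not. The sign of the monodromy then defines a connected \'etale double cover of the general fiber of $\cG_T$. The local monodromy at each node is a $3$-cycle, so we get an \'etale double cover of all of $\cG_T$, with connected fibers. Let $\varepsilon$ be the associated line bundle of order $2$. It has no section on any fiber. By the Riemann--Roch theorem, $\mathcal W=g_*(\omega\otimes\varepsilon)$ has rank $2$ and degree $\lambda$.

The bundle $\omega^2$ is relatively globally generated, so by Lemma \ref{l.nodes} the same holds for $\omega$. Thus $\cG_T$ maps birationally onto a divisor of $\PP(\mathcal H)$, defined by a line subbundle $N\subset\Sym^4\mathcal H$. We have $\kappa=4\lambda-\deg N$, that is, $\deg N=\lambda$.

Let $s_0,s_1$ be a local basis of $\mathcal W$. The products $s_0^2$, $s_0s_1$, $s_1^2$ are conics $Q_0,Q_1,Q_2\in\Sym^2\mathcal H$, and the quartic $Q_0Q_2-Q_1^2$ vanishes on the fibers. It is not zero on a general fiber. Indeed, otherwise $Q_0$ would be the square of a linear form, and $\varepsilon$ would be trivial there. This quartic defines a nonzero map $(\det\mathcal W)^2\to N$. Hence $2\lambda\le\lambda$, a contradiction.
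\end{proof}

\subsection{The eigenforms}

By Lemma \ref{l.rigid}, a generator $\sigma$ of the deck group is defined over all of $Z$. Consider the $\sigma$-equivariant morphism
$$\varphi:\cC\to P,\qquad x\mapsto[x-\sigma x].$$
It is injective on each fiber $C$, because $C$ is not hyperelliptic and $\sigma$ acts freely.

Let $\zeta=e^{2\pi i/3}$. The space $\varphi^*H^0(\Omega^1_P)$ is the sum of two eigenspaces $W_1$ and $W_2$ of $\sigma$, with eigenvalues $\zeta$ and $\zeta^2$. We call their nonzero elements \emph{eigenforms}. They extend to a smooth projective model of $\cC$. On each fiber, $W_1$ and $W_2$ restrict isomorphically to $H^0(K_G+\eta)$ and $H^0(K_G-\eta)$, where $\eta$ is a line bundle of order $3$. We choose bases $\alpha_1,\alpha_2$ of $W_1$ and $\beta_1,\beta_2$ of $W_2$.

\begin{lemma}\label{l.dim}
We have $\dim Z\le2$.
\end{lemma}

\begin{proof}
The tangent space of $Z$ injects into the dual of the $6$-dimensional space $H^0(2K_G)$. Since $P$ is constant, it annihilates the image of the multiplication $W_1\otimes W_2\to H^0(2K_G)$. It is enough to see that this multiplication is injective.

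If it is not, the pencils $|K_G+\eta|$ and $|K_G-\eta|$ have the same moving part. As $2\eta\neq0$ and $G$ is not hyperelliptic, the moving part is $|K_G-p|$ for some point $p$. Then $\eta\sim q-p$ and $-\eta\sim q'-p$, so $q+q'\sim2p$. This forces $q=p$, which is absurd.
\end{proof}

\begin{lemma}\label{l.rel}
There are holomorphic $1$-forms $a_j,b_j$ on $\bar Z$ such that, on $\cC$,
\begin{equation}\label{e.rel}
\alpha_1\wedge\alpha_2=a_1\wedge\beta_1+a_2\wedge\beta_2,\qquad
\beta_1\wedge\beta_2=b_1\wedge\alpha_1+b_2\wedge\alpha_2.
\end{equation}
\end{lemma}

\begin{proof}
Consider the exact sequence
$$0\to f^*\Omega^2_Z\to\Omega^2_{\cC}\to f^*\Omega^1_Z\otimes\Omega^1_{\cC/Z}\to0.$$
It shows that the $\zeta^2$-eigensheaf of $f_*\Omega^2_\cC$ is $\Omega^1_Z\otimes W_2$. This gives the first relation, with forms $a_j$ on $Z$. The Hodge metric on $W_2$ is constant. So the $a_j$ are constant linear combinations of the fiber integrals $f_*(\alpha_1\wedge\alpha_2\wedge\bar\beta_l)$. These integrals extend to $\bar Z$ as closed currents of type $(1,0)$, hence as holomorphic forms. The second relation is symmetric.
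\end{proof}

These relations are instances of the adjoint construction of Collino and Pirola \cite{CP}.

\subsection{The case of an invariant pencil}

\begin{proposition}\label{p.inv}
If two linearly independent eigenforms have zero wedge product, then $Z$ dominates a curve of genus $2$.
\end{proposition}

\begin{proof}
The two forms are pulled back by a fibration $\cC\to D$, where $D$ has genus $\gamma\ge2$. The map $\sigma$ preserves the foliation defined by an eigenform, so it acts on $D$, nontrivially. Let $e$ be the degree of the map from a general fiber $C$ to $D$. This map is ramified, because $C$ varies in moduli. Hence $e\ge2$ and $e(2\gamma-2)<12$, so $\gamma\le3$. Therefore $\sigma$ has a fixed point on $D$. It acts freely on the fiber of $C\to D$ above this point, so $3$ divides $e$. Thus $e=3$ and $\gamma=2$, and $D$ has an equation
$$v^3=p(x):=\frac{(x-x_1)(x-x_2)}{(x-x_3)(x-x_4)}.$$

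Let $K=\C(Z)$, and let $C\to G$ now denote the generic fiber. We have $K(C)=K(G)(v)$. The function $x$ has degree $3$ on $G$, and it is totally ramified above the four points $x_i$. The rest of its ramification divisor has degree $2$, which leaves two cases. We write $\equiv$ for equality modulo cubes.

\smallskip

\emph{First case: there is a fifth point $s\in\PP^1(K)$ of total ramification.} The extension $K(G)/K(x)$ is geometrically cyclic. It is totally ramified at a rational place and $\zeta\in K$, so it is cyclic. Since $G$ varies in moduli, $s$ is not constant.

The extension $K(C)/K(x)$ has group $(\mathbf Z/3)^2$. Besides $G$ and $D$, it has two intermediate cyclic covers. Their first cohomology groups lie in that of $P$, so they are constant as variations of Hodge structure. Both covers are branched at $s$, and each $x_i$ is a branch point of exactly one of them. Neither is branched at $s$ alone. Neither is branched at $s$ and exactly three of the $x_i$, as it would then be a non-constant curve of genus $2$. So each is branched at $s$ and two of the $x_i$, at which $p$ has the same valuation. Their equations can thus be written
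$$w_1^3=c_1(x-x_1)(x-x_2)(x-s),\qquad w_2^3=c_2(x-x_3)(x-x_4)(x-s),$$
with $c_1,c_2\in K^*$. Comparing valuations gives $p\equiv w_1^3/w_2^3$ in $K(x)$, so $c_1\equiv c_2$.

The periods of $dx/w^2$ on the curve $w^3=c_0\prod_{i=1}^3(x-e_i)$ are constant multiples of $\bigl(c_0^2\prod_{i<j}(e_i-e_j)\bigr)^{-1/3}$. Here they have no monodromy. Hence $c_1^2(s-x_1)(s-x_2)$ and $c_2^2(s-x_3)(s-x_4)$ are cubes in $K$. So $p(s)$ is a cube, and $Z$ dominates $D$.

\smallskip

\emph{Second case: there are two simple branch points.} The Galois closure $N$ of $K(G)/K(x)$ has group $S_3$. Its quadratic subfield $M$ is the function field of a curve of genus $0$ over $K$, with an involution $\iota$. Write $N=M(q^{1/3})$, so that $\iota q\equiv q^{-1}$. The valuation of $q$ is nonzero modulo $3$ exactly at the eight geometric points above the $x_i$. It takes opposite values modulo $3$ at the two points above each $x_i$.

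Put $\varrho=q/p$, so that $\varrho\cdot\iota\varrho\equiv p$. Above each $x_i$ there is exactly one point $u_i$ where the valuation of $\varrho$ is nonzero modulo $3$. This point is $K$-rational. So $M=K(u)$, and modulo cubes we may take
$$\varrho=c_0\,\frac{(u-u_1)(u-u_2)}{(u-u_3)(u-u_4)},\qquad c_0\in K^*.$$

The curve $D':w^3=\varrho$ has genus $2$. It is a quotient of the curve $\tilde C$ with function field $N(v)$, which is a double cover of $C$. The involution of $\tilde C$ over $C$ sends the Kummer characters $\varrho^{\pm1}$ to the different characters $(\iota\varrho)^{\pm1}$. Hence the map $H^1(D')\to H^1(\tilde C)\to H^1(C)$ is injective. Its image lies in the Prym part, because $\sigma$ acts nontrivially on $w$. So $H^1(D')$ is constant. It follows that the cross-ratio of the $u_i$ is constant, and we choose $u$ so that the $u_i$ lie in $\C$. The absence of monodromy then shows that $c_0$ is a cube, and we take $c_0=1$.

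Write $x=Q_1(u)/Q_0(u)$ with $Q_0,Q_1\in K[u]$ of degree at most $2$. Then
\begin{equation}\label{e.interp}
Q_1(u_i)=x_iQ_0(u_i),\qquad i=1,\dots,4.
\end{equation}
Put $\ell_i=Q_0(u_i)$. The norm of $u-u_i$ to $K(x)$ is $Q_1(u_i)-xQ_0(u_i)=\ell_i(x_i-x)$, divided by a factor independent of $i$. Therefore
$$\varrho\cdot\iota\varrho=p\cdot\frac{\ell_1\ell_2}{\ell_3\ell_4},$$
and $\ell_1\ell_2/\ell_3\ell_4$ is a cube in $K$.

The complex solutions $(Q_0,Q_1)$ of \eqref{e.interp} form a vector space $V$ of dimension at least $2$, on which the $\ell_i$ are linear forms. If two of them vanish at a solution, then $Q_0$ and $Q_1$ are multiples of the same quadratic polynomial, and the other two equations force $Q_0=Q_1=0$. So $\dim V=2$, and the $\ell_i$ are pairwise independent. Our solution is a $K$-point of $\PP(V)$. It is not constant, since otherwise $q\equiv\varrho p$, and with it $N$, would be defined over $\C$. Hence $Z$ dominates the curve $y^3=\ell_1\ell_2/\ell_3\ell_4$, which has genus $2$.
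\end{proof}

\subsection{The Albanese map}

\begin{proof}[Proof of Theorem \ref{t.prym}]
Assume that the Albanese map of $\bar Z$ is surjective. Then $h^0(\Omega^1_{\bar Z})\le\dim Z\le2$, and $Z$ dominates no curve of genus $2$. By Proposition \ref{p.inv},
\begin{equation}\label{e.nonzero}
\text{two independent eigenforms have nonzero wedge product.}
\end{equation}
In particular the $a_j$ in \eqref{e.rel} are not both zero, and neither are the $b_j$. We distinguish three cases.

\smallskip

\emph{Case 1: $\dim Z=1$.} As $h^0(\Omega^1_{\bar Z})\le1$, there are nonzero forms $\beta\in W_2$ and $\alpha\in W_1$ with
$$f_*(\alpha_1\wedge\alpha_2\wedge\bar\beta)=0,\qquad f_*(\alpha\wedge\bar\beta_1\wedge\bar\beta_2)=0.$$
Let $H=W_1\oplus\overline{W}_2$ be the $\zeta$-eigenspace of $H^1(P,\C)$. The two equalities give
\begin{equation}\label{e.triple}
f_*(\alpha\wedge\bar\beta\wedge w)=0\quad\text{for all }w\in H.
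\end{equation}

Take $T\to\bar Z$ as in Lemma \ref{l.nodes}, and let $X\to T$ be the minimal resolution of $\cC_T$. Since all nodes are totally ramified, $\sigma$ preserves every component of every fiber. So the sheaves $R^0$ and $R^2$ of this fibration, with complex coefficients, have no $\zeta$-eigenspace. The first cohomology of a semistable fiber injects into that of a nearby fiber. Hence the $\zeta$-eigensheaf of $R^1$ is the constant sheaf $H$. By the Leray spectral sequence, the $\zeta$-eigenspace of $H^2(X,\C)$ is $H^1(T,\C)\cup H$.

The class of $\bar\alpha\wedge\beta$ belongs to this eigenspace. So \eqref{e.triple} gives
$$\int_X\alpha\wedge\bar\beta\wedge\bar\alpha\wedge\beta=0.$$
Therefore $\alpha\wedge\beta=0$, contrary to \eqref{e.nonzero}.

\smallskip

\emph{Case 2: $\dim Z=2$, and the $a_j$ or the $b_j$ are linearly dependent.} By symmetry and a change of basis, we may assume that $\beta_1\wedge\beta_2=b\wedge\alpha_1$ with $0\ne b\in H^0(\Omega^1_{\bar Z})$. As this space has dimension at most $2$, we can write
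$$\alpha_1\wedge\alpha_2=a\wedge\beta+b\wedge\beta',\qquad a\in H^0(\Omega^1_{\bar Z}),\quad\beta,\beta'\in W_2.$$
Near a general point of the threefold $\cC$, let $\xi$ be a vector field spanning the kernel of $\beta_1\wedge\beta_2$. The forms $\beta_1,\beta_2,b,\alpha_1$ vanish on $\xi$. Contracting the last equality with $\xi$ gives
$$-\alpha_2(\xi)\,\alpha_1=a(\xi)\,\beta.$$
By \eqref{e.nonzero}, this forces $\alpha_2(\xi)=0$. Thus $\xi$ lies in the kernel of $d\varphi$, and it projects to a tangent vector of the foliation $b=0$ of $Z$. Above a general local leaf of this foliation, $\varphi$ has rank $1$. So the curves $\varphi(C)$ coincide along the leaf. As $\varphi$ is injective on each $C$, these curves $C$ are all isomorphic, a contradiction.

\smallskip

\emph{Case 3: $\dim Z=2$, and both pairs are bases of $H^0(\Omega^1_{\bar Z})$.} Then $a_1\wedge a_2\ne0$, because the Albanese map is surjective. We choose new bases of $W_1$ and $W_2$ so that \eqref{e.rel} reads
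$$\alpha_1\wedge\alpha_2=-c_1(a_1\wedge\beta_2-a_2\wedge\beta_1),\qquad\beta_1\wedge\beta_2=-c_2(a_1\wedge\alpha_2-a_2\wedge\alpha_1),$$
with $c_1,c_2\in\C^*$. Rescaling the two bases, we may assume that $c_1=c_2=1$. Put
$$\theta_i^{(l)}=a_i+\zeta^l\alpha_i+\zeta^{2l}\beta_i,\qquad i=1,2,\quad l=0,1,2.$$
The two relations say that $\theta_1^{(l)}\wedge\theta_2^{(l)}$ does not depend on $l$. If this $2$-form were nonzero, the six forms would lie in a common plane at a general point. But their span contains $a_1,a_2,\alpha_1$, so it has dimension $3$. Hence the $2$-form is zero.

So $\theta_1^{(0)}$ and $\theta_2^{(0)}$ are pulled back by a fibration $h:\cC\to D$ onto a curve of genus $\gamma\ge2$. The map $(h,h\sigma,h\sigma^2):\cC\to D^3$ has rank $3$. Let $e$ be the degree of $h$ on a general fiber $C$. The ramification divisor of the map to $D^3$ has nonnegative degree on $C$, which gives $12\ge3e(2\gamma-2)$. As $C$ has genus $7$, we get $e=\gamma=2$.

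Let $\tau$ be the involution of $C$ over $D$. Its invariant forms are spanned by the $\alpha_i+\beta_i$. It acts by $-1$ on their orthogonal complement, which contains the pull-back of $H^0(K_G)$. Since $H^0(K_G)$ embeds $G$, the map $C\to G$ is invariant under $\tau$. This is impossible for a map of degree $3$.
\end{proof}

\section{Curves of bounded genus and unbounded degree}

\subsection{The field of bounded functions}

Let $(B_i)_{i\ge1}$ be smooth projective complex curves of bounded genus. Fix a non-principal ultrafilter on the positive integers. Let $\KK$ be the ultraproduct of the fields $\C(B_i)$, and let $\Omega\subset\KK$ be the ultrapower of $\C$. Denote by $\kk\subset\KK$ the subfield represented by sequences of functions of bounded degree.

As the genus is bounded, we can write $\C(B_i)=\C(t_i,u_i)$ with $t_i,u_i$ of bounded degree and $t_i$ non-constant. Let $t,u\in\kk$ be the classes of these sequences. A sequence of functions has bounded degree if and only if it satisfies polynomial relations of bounded degree with the $t_i$. So $\kk$ is the algebraic closure of $\Omega(t)$ in $\KK$, and it is equal to $\Omega(t,u)$.

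Thus $\kk$ is the function field of a smooth projective curve $B_\infty$ over $\Omega$. This curve, and any object of finite type over it, specializes to $B_i$ for almost all $i$. If $\kk'$ is a finite extension of $\kk$, the pair $\kk'\subset\kk'\otimes_\kk\KK$ arises in the same way from covers of the $B_i$ of bounded genus. So we may extend $\kk$ freely.

The derivations $d/dt_i$ define a derivation $\partial$ of $\KK$. It preserves $\kk$, and its field of constants is $\Omega$. Let $\cU$ be a differential closure of $\KK$. Its field of constants is also $\Omega$.

\subsection{The closure of a limit point}

We need the following theorem of Buium \cite{Bu}; see also \cite{Hr}.

\begin{theorem}[Buium]\label{t.buium}
Let $A$ be an abelian variety over $\cU$. Let $X\subset A$ be an irreducible subvariety with finite stabilizer, such that $X-X$ generates $A$. Assume that a coset of a finite-dimensional differential algebraic subgroup of $A(\cU)$ meets $X$ in a Zariski dense set. Then $A$ is isogenous to an abelian variety defined over $\Omega$.
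\end{theorem}

Bounds for the poles of Manin's homomorphism, as in the next proof, are familiar from Buium's work on heights \cite{Bu2}.

\begin{proposition}\label{p.alb}
Let $z$ be a $\KK$-point of a variety over $\kk$, and let $Z$ be its Zariski closure over $\kk$. Then $Z$ is geometrically irreducible, and the Albanese map of a smooth projective model of $Z_{\bar\kk}$ is surjective.
\end{proposition}

\begin{proof}
The first assertion holds because $\kk$ is algebraically closed in $\KK$. Suppose that the second fails. We divide the Albanese variety by the stabilizer of the image of $Z$, and we extend $\kk$. This gives an abelian variety $A$ over $\kk$ and a point $\nu\in A(\KK)$ with the following properties: the closure $X$ of $\nu$ over $\kk$ has positive dimension and finite stabilizer, and $X-X$ generates $A$.

We may assume that $A$ extends to a semiabelian scheme over $B_\infty$. For almost all $i$ we then have a semiabelian scheme $A_i$ over $B_i$, and $\nu$ is represented by rational sections $\nu_i$ of $A_i$.

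Let $\omega_1,\dots,\omega_m$ be a basis of invariant differentials of $A$. Choose nonzero operators $L_j\in\kk[\partial]$ which annihilate the periods of $\omega_j$. Manin's homomorphism \cite{Ma}
$$\mu:A(\cU)\to\cU^m,\qquad\mu(x)=\Bigl(L_j\int_0^x\omega_j\Bigr)_j,$$
is differential algebraic and defined over $\kk$, and its kernel is finite-dimensional.

We claim that $\mu(\nu)\in\kk^m$. Near any point of $B_i$, a positive multiple of $\nu_i$ is a holomorphic section of $A_i$. So it is the exponential of a holomorphic section of the Lie algebra. Up to a rational multiple of a period, $\int_0^{\nu_i}\omega_j$ is therefore meromorphic there, with a pole no worse than that of $\omega_j$ as a rational section of the Hodge bundle. The poles of the components of $\mu(\nu_i)$ are thus controlled by those of the $\omega_j$, of $d/dt_i$, and of the coefficients of the $L_j$. Their total degree is bounded independently of $i$, which proves the claim.

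The set $\{x\in X(\cU):\mu(x)=\mu(\nu)\}$ is therefore definable over the differential field $\kk$. Its Zariski closure is defined over $\kk$ and contains $\nu$, so it is $X$. By Theorem \ref{t.buium}, after an isogeny and an extension of $\kk$ we may assume that $A$ is defined over $\Omega$.

Now let $\ell:A(\cU)\to\cU^m$ be the logarithmic derivative, whose kernel is $A(\Omega)$. The components of $\ell(\nu)$ are represented by quotients of holomorphic $1$-forms on $B_i$ by $dt_i$. They have bounded degree, so $\ell(\nu)\in\kk^m$. As before, it follows that $X\cap(\nu+A(\Omega))$ is Zariski dense in $X$. Hence $X_0=X-\nu$ is defined over $\Omega$. The set $\{x\in A:X=X_0+x\}$ is finite, is defined over $\kk$, and contains $\nu$. So $\nu$ is algebraic over $\kk$, which contradicts $\dim X>0$.
\end{proof}

\subsection{Proof of Theorem \ref{t.cover}}

Suppose that the theorem fails for some $c$. Passing to minimal models, we get a sequence of maps $S_i\dashrightarrow Y_i$ as in \S\ref{ss.num}, with $p_g(Y_i)\to\infty$. Section 3 provides curves $B'_i$ and rational maps $\psi_i:B_i'\dashrightarrow\cR$. By Proposition \ref{p.bounded} the $B_i'$ have bounded genus, so we can form the fields $\kk\subset\KK$ from them. The $\psi_i$ define a point $\psi\in\cR(\KK)$. By the same proposition, its image under the Prym map lies in $\cA(\kk)$.

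The point $\psi$ does not lie in $\cR(\kk)$. Otherwise, for almost all $i$, the generic fiber of $Y_i\times_{B_i}B_i'$ would be a plane quartic whose coefficients are functions of bounded degree on $B_i'$. By adjunction in $\PP^2\times B_i'$, the geometric genus of a resolution of this surface would be bounded. But it is at least $p_g(Y_i)$.

So the closure $Z$ of $\psi$ over $\kk$ has positive dimension, and it lies in a fiber of the Prym map. By Proposition \ref{p.alb}, its Albanese map is surjective. The field $\bar\kk$ is algebraically closed of characteristic $0$ and has the cardinality of the continuum, so it is isomorphic to $\C$. Theorem \ref{t.prym} therefore applies to $Z_{\bar\kk}$, and gives a contradiction. \qed

\section{Examples}

\begin{example}
The hypothesis on the canonical map of $Y$ cannot be removed from Theorem \ref{t.cover}. A K3 surface with nine cusps, branched over the dual of a plane cubic, has an abelian surface as a triple cover. From this cover, the construction by generating pairs gives maps $S\to Y$ of degree $3$ with $p_g(S)=p_g(Y)$ arbitrarily large \cite[\S4.1]{MP}. There the canonical map of $Y$ has degree $2$.
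\end{example}

\begin{example}
The first case of Proposition \ref{p.inv} does occur. Keep its notation, let $s$ vary, and take $c_1=c_2=(s-x_1)(s-x_2)$. Let $C$ be the curve with function field $\C(x,w_1,w_2)$, and let $G$ be its quotient with function field $\C(x,w_1w_2)$. Then $G$ is a smooth plane quartic and $C\to G$ is \'etale. The Prym variety is isogenous to the product of $JD$ and the square of the equianharmonic elliptic curve. The period computation in that proof shows that it becomes constant once $p(s)^{1/3}$ is adjoined. So the curve $D$, of genus $2$, has a non-constant rational map to a Prym fiber. By Theorem \ref{t.prym}, no curve of smaller genus has one.
\end{example}

The ultrafilter in Section 5 makes our bound ineffective.

\smallskip

{\bf Question:} What is the largest geometric genus of a surface in case (B) whose canonical map has degree $3$?

\end{document}
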